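\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\lp}{\mathrm{lp}}

\title{A Constant Approximation for $k$-Node-Connectivity, for Every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the problem of finding a cheapest $k$-node-connected spanning subgraph, where $k$ is part of the input. It has been open whether this problem admits a constant approximation, even when the connectivity of a given network has to go up by just one. We show that it does, in directed as well as undirected graphs, and that its standard LP relaxation has constant integrality gap. The best earlier guarantee valid for all $k$ was $O(\log^2 k)$ in the worst case.
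\end{abstract}

\section{Introduction}
A basic task in network design is to buy a cheap network that stays connected after a given number of failures. For edge failures, a $2$-approximation is known however many failures must be tolerated~\cite{KV94}. Node failures are much less understood. They lead to the following two problems.

\smallskip\noindent
{\bf $k$-Connected Subgraph ($k$-CS) problem.} The input is a simple directed or undirected graph $G=(V,E)$ on $n$ nodes, costs $c:E\to\mathbb{Q}_{\ge0}$, and an integer $1\le k<n$. We look for a cheapest $F\subseteq E$ such that $(V,F)$ is \emph{$k$-connected}, meaning that it is (strongly) connected after the removal of any set of fewer than $k$ nodes. We assume that $G$ itself is $k$-connected.

\smallskip\noindent
{\bf Node-Connectivity Augmentation (NCA) problem.} This is the case of $k$-CS in which a $(k-1)$-connected spanning subgraph $(V,F_0)$ comes for free.

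\paragraph*{NCA and relation to Node-Tree Augmentation.}
For $k=2$ and a tree $F_0$, NCA is Node-Tree Augmentation. With unit costs, the factor $2$ for this case was improved in~\cite{Nut20,AHS22}, and then to $1.8596$ by Hyatt-Denesik, Jabal Ameli and Sanit\`a~\cite{HJS22}. These results go through a reduction to a Steiner problem and an analysis by witness trees. G\'alvez et al.~\cite{GHJS23} treated the opposite extreme, where $n-k$ is a small constant. For general $k$, the best factor we are aware of is $O(\log\frac{n}{n-k})$, due to Nutov~\cite{Nut14}. This is unbounded when $k=n-o(n)$.

\paragraph*{Earlier bounds for $k$-CS.}
Ravi and Williamson announced an $O(\log k)$-approximation for undirected $k$-CS, and later withdrew the claim~\cite{RW97}. Cheriyan, Vempala and Vetta~\cite{CVV03} recovered that factor for $n\ge 6k^2$. Building on Kortsarz and Nutov~\cite{KN05}, Fakcharoenphol and Laekhanukit~\cite{FL12} obtained $O(\log^2k)$ for all $k$, and Nutov~\cite{Nut14} refined this to $O(\log k\cdot\log\frac{n}{n-k})$. Constant factors are known for undirected graphs with many nodes. Cheriyan and V\'egh~\cite{CV14} gave a $6$-approximation for $n=\Omega(k^4)$, the range was extended to $n=\Omega(k^3)$ in~\cite{FNR15}, and Nutov~\cite{Nut22} reached $4+\varepsilon$ for fixed $k$.

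The standard lower bound for $k$-CS is the set-pair relaxation, which goes back to Frank and Jord\'an~\cite{FJ95}. A \emph{pair} $X=(A,B)$ consists of two disjoint nonempty sets of nodes. Let $\delta(X)$ be the set of edges of $G$ from $A$ to $B$, and let
\[
 q:=n-k,\qquad p(X):=|A|+|B|-q=k-|V\setminus(A\cup B)|.
\]
By Menger's theorem, a $k$-connected graph has at least $p(X)$ edges from $A$ to $B$. Hence the optimum is at least
\[
 \lp:=\min\{c^\top x:\ x\in[0,1]^E,\ x(\delta(X))\ge p(X)\text{ for every pair }X\}.
\]

\paragraph*{Our results and techniques.}
We give a constant approximation for $k$-CS with no assumption on $k$, on $n$, or on the costs.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm for $k$-CS whose output costs at most $86\cdot\lp$ in directed graphs, and at most $172\cdot\lp$ in undirected graphs.
\end{theorem}

We have not tried to optimize these constants. For NCA, a separate argument gives much smaller ones.

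\begin{theorem}\label{thm:aug}
There is a deterministic polynomial-time algorithm for NCA whose output costs at most $4\cdot\lp$ in directed graphs, and at most $6\cdot\lp$ in undirected graphs.
\end{theorem}

The point of both theorems is that they hold for every $k$. In restricted ranges, such as Node-Tree Augmentation, the earlier factors remain better.

The known algorithms for all $k$ raise the connectivity one unit at a time, and this alone loses a factor $\log k$. Iterative rounding would avoid that loss, but a vertex of the relaxation need not have any large fractional coordinate~\cite{ACL13}. We use a tight \emph{constraint} of the vertex in place of a large coordinate. If $(A_0,B_0)$ is tight, then we can round, with no loss in cost, so that every node of $A_0$ has $k$ disjoint paths to every node of $B_0$ (Lemma~\ref{lem:tight}).

Such a step makes progress proportional to $|A_0|$, which may be tiny. To control this, we work inside a set $L$ of nodes with similar neighborhoods and consider its excess $h=|L|-q$. If $h\le0$, known results on rooted connectivity solve the part of the problem inside $L$. Otherwise, $h$ turns out to govern both sides of the argument. It is enough to deal with $h$ nodes of $L$, and nine rooted computations remove all violated pairs with $|A|\le h/8$. Eight tight pairs then suffice. The plan of first removing small violated sets by rooted computations comes from Cheriyan and V\'egh~\cite{CV14}.

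\section{Uncrossing}\label{sec:uncross}
This section develops the rounding tools. From here on $G$ is directed; we return to undirected graphs at the end of each main proof.

For a pair $X=(A_X,B_X)$, we call $A_X$ its \emph{tail set} and $B_X$ its \emph{head set}. We write $X\preceq Y$, and say that $X$ is \emph{below} $Y$, if $A_X\subseteq A_Y$ and $B_X\supseteq B_Y$. Two pairs are \emph{dependent} if their tail sets intersect and their head sets intersect. Their \emph{meet} and \emph{join} are
\[
 X\wedge Y=(A_X\cap A_Y,\ B_X\cup B_Y),\qquad X\vee Y=(A_X\cup A_Y,\ B_X\cap B_Y).
\]
Let $\chi_X$ be the incidence vector of $\delta(X)$. Directly from the definitions,
\begin{align}
 p(X)+p(Y)&=p(X\wedge Y)+p(X\vee Y),\label{eq:mod}\\
 \chi_X+\chi_Y&\ge\chi_{X\wedge Y}+\chi_{X\vee Y},\label{eq:sub}\\
 X\preceq Y\preceq Z\ &\Longrightarrow\ \delta(X)\cap\delta(Z)\subseteq\delta(Y).\label{eq:convex}
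\end{align}

Our algorithms start from a set of arcs $F_0$ and keep a growing set $F\supseteq F_0$ of bought arcs. Define
\[
 \cP:=\{X:\delta(X)\cap F_0=\emptyset\},\qquad \cP_U:=\{X\in\cP:A_X\subseteq U\}\quad\text{for }U\subseteq V.
\]
These families contain the meet and the join of any two dependent members. A pair $X\in\cP$ is \emph{deficient} if $|F\cap\delta(X)|<p(X)$, and \emph{covered} otherwise. Once no pair is deficient, $(V,F)$ is $k$-connected. Indeed, if removing a set $S$ with $|S|<k$ destroys strong connectivity, then $V\setminus S$ splits into a pair $X$ with $F\cap\delta(X)=\emptyset$ and $p(X)=k-|S|>0$.

For a family $\cF$ of pairs, let
\[
 P(\cF):=\{z\in[0,1]^E:\ z_e=1\text{ for }e\in F,\ \ z(\delta(X))\ge p(X)\text{ for }X\in\cF\}.
\]
The \emph{cost} of $z$ is $\sum_{e\notin F}c_ez_e$. A pair $X$ is \emph{tight} if $z(\delta(X))=p(X)$. To \emph{buy} an integral $z$ is to add its support to $F$. Fix an optimal solution $x^*$ of the relaxation, and let
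\[
 \lambda(U):=\sum_{uv\in E:\,u\in U}c_{uv}x^*_{uv},\qquad\text{so that }\lambda(V)=\lp.
\]
If $\cF\subseteq\cP_U$, then $P(\cF)$ always has a point of cost at most $\lambda(U)$: take $1$ on $F$, take $x^*$ on the other arcs with tail in $U$, and take $0$ elsewhere.

\paragraph*{Computation.}
Split each node $w$ into $w^-,w^+$, with an arc $w^-w^+$ of capacity $1$ and an arc $w^+w^-$ of infinite capacity. Replace each $uv\in E$ by $u^+v^-$, of infinite capacity if $uv\in F_0$ and of capacity $z_{uv}$ otherwise. Given a finite cut, let $A$ be the nodes with both copies on the source side, and $B$ those with neither. The cut has capacity $z(\delta(A,B))+k-p(A,B)$. Each condition $u\in A$, $v\in B$, $A\subseteq U$, $(A,B)\preceq X_0$ or $(A,B)\succeq X_0$ just fixes the side of some copies.

Trying all $u,v$, we can therefore separate over the families defined by such conditions, and find optimal vertices of their polytopes and faces in polynomial time~\cite{GLS88}. For $z\in P(\cP_U)$, the inclusionwise smallest minimum cut also gives the lowest tight pair of $\cP_U$ with $u\in A$ and $v\in B$, if there is one.

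\medskip
The next two lemmas are versions of standard uncrossing arguments for pairs (see~\cite{FJ95,CVV06}). In the first, members of $\cF$ may have an empty head set; \eqref{eq:mod} and \eqref{eq:sub} still hold.

\begin{lemma}\label{lem:basis}
Let $z$ be a vertex of $P(\cF)$ and let $E_z=\{e:0<z_e<1\}$. There is a family $\cL\subseteq\cF$ of tight, deficient pairs such that:
\begin{enumerate}[label=(\roman*),nosep]
\item the vectors $\chi_X$ for $X\in\cL$, restricted to $E_z$, span $\mathbb{R}^{E_z}$;
\item any two members of $\cL$ whose meet and join both lie in $\cF$ are comparable.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $E_z\neq\emptyset$, and restrict all vectors to $E_z$. Since $z$ is a vertex, the vectors of the tight pairs span $\mathbb{R}^{E_z}$. So there are positive weights $\mu_X$ on the tight pairs such that $w=\sum\mu_X\chi_X$ lies in none of the finitely many proper subspaces spanned by such vectors. Among all $y\ge0$ on the tight pairs with $\sum y_X\chi_X=w$ and $\sum y_X=\sum\mu_X$, choose one maximizing $\sum y_X(|A_X|-|B_X|)^2$. Let $\cL$ consist of the pairs with $y_X>0$ and $\chi_X\ne0$. Then (i) holds by the choice of $w$. Each member is tight and has a fractional arc, so it is deficient.

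Suppose $X,Y\in\cL$ violate (ii). By \eqref{eq:mod} and \eqref{eq:sub}, their meet and join are tight, and \eqref{eq:sub} is an equality on $E_z$. We can thus move a little weight from $X,Y$ to $X\wedge Y,X\vee Y$. The two new values of $|A|-|B|$ have the same sum as the old ones and lie strictly further apart. This increases the objective, a contradiction.
\end{proof}

We call $\cL$ a \emph{basis} of $z$. A family is \emph{cross-free} if any two dependent members are comparable.

\begin{lemma}\label{lem:tu}
A vertex $z$ is integral if it has a cross-free basis $\cL$ with one of these properties:
\begin{enumerate}[label=(\alph*),nosep]
\item any two members above a common member are dependent;
\item any two members below a common member are dependent;
\item some tight pair $X_0$ is comparable with all members, those below $X_0$ satisfy (a), and those above $X_0$ satisfy (b).
\end{enumerate}
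\end{lemma}
\begin{proof}
We build a directed tree with one arc for each member. In case (a), the members above any given member form a chain. Take one node per member and an extra root. Let the arc of $X$ go from the node of $X$ to the node of the next member above $X$, or to the root if there is none. Case (b) is symmetric, with arcs pointing away from the root. In case (c), add $X_0$ to $\cL$, build the trees for the two sides, and identify the two arcs of $X_0$.

For $e\in E$, the members $X$ with $e\in\delta(X)$ are pairwise dependent, so they form a chain. By \eqref{eq:convex}, their arcs form a directed path in the tree. The matrix with rows $\chi_X$, $X\in\cL$, is thus a network matrix, and is totally unimodular~\cite[Section 19.3]{Sch86}. The coordinates of $z$ on $E_z$ are the unique solution of a system given by a submatrix and an integral right-hand side. Hence $E_z=\emptyset$.
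\end{proof}

We now come to our main tool. Its integrality statement is an analogue, for pairs, of Schrijver's theorem on bibranchings~\cite{Sch82}. What matters to us is that keeping $X_0$ tight covers many pairs that the rounding never looks at.

\begin{lemma}\label{lem:tight}
Let $z\in P(\cP_U)$ and let $X_0=(A_0,B_0)\in\cP_U$ be tight. In polynomial time we can cover all pairs of $\cP_U$ that are dependent with $X_0$, at cost at most
\[
 \sum\{c_{uv}z_{uv}:\ uv\in E\setminus F,\ u\in A_0\text{ or }v\in B_0\}.
\]
\end{lemma}
\begin{proof}
Let $\cF$ be the pairs of $\cP_U$ comparable with $X_0$. Every arc in $\delta(X)$, for $X\in\cF$, has its tail in $A_0$ or its head in $B_0$. Set $z$ to zero on all other arcs outside $F$. The result has the stated cost, and lies in the face of $P(\cF)$ on which $X_0$ is tight. Let $z'$ be a cheapest vertex of this face, and let $\cL$ be a basis of $z'$.

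Two dependent pairs on the same side of $X_0$ have their meet and join on that side, and pairs on opposite sides are comparable. So $\cL$ is cross-free. Two pairs below $X_0$ that are above a common pair are dependent, since their tail sets intersect and their head sets contain $B_0$. The symmetric statement holds above $X_0$. By Lemma~\ref{lem:tu}(c), $z'$ is integral, and we buy it.

If $Y\in\cP_U$ is dependent with $X_0$, then $Y\wedge X_0$ and $Y\vee X_0$ lie in $\cF$. By \eqref{eq:sub} and \eqref{eq:mod},
\begin{align*}
 z'(\delta(Y))&\ge z'(\delta(Y\wedge X_0))+z'(\delta(Y\vee X_0))-z'(\delta(X_0))\\
 &\ge p(Y\wedge X_0)+p(Y\vee X_0)-p(X_0)=p(Y).\qedhere
\end{align*}
\end{proof}

The last lemma of this section is known. It is the rooted connectivity algorithm of Frank and Tardos~\cite{FT89}, with an auxiliary root attached to $k$ nodes outside $U$ as in Khuller and Raghavachari~\cite{KR96}. We include its short proof.

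\begin{lemma}\label{lem:root}
If $|U|\le q$, then in polynomial time we can cover $\cP_U$ at cost at most $\lambda(U)$.
\end{lemma}
\begin{proof}
Add to $\cP_U$ every $(A,\emptyset)$ with $\emptyset\ne A\subseteq U$. Since $p(A,\emptyset)\le0$, the polytope is unchanged, and none of the new members is in a basis. Any two members with intersecting tail sets now have their meet and join in the family. So every basis is cross-free, and two members above a common member are comparable, hence dependent. By Lemma~\ref{lem:tu}(a), a cheapest vertex is integral.
\end{proof}

\section{Constant approximation for \texorpdfstring{$k$}{k}-Connected Subgraph}
In this section we prove Theorem~\ref{thm:main}. All the coverings below are computed in polynomial time.

\subsection{Preprocessing}
We let $F_0$ be a cheapest set of arcs in which every in-degree and every out-degree is at least $k$. These constraints form a bipartite incidence system, and $x^*$ satisfies them. So $F_0$ can be found in polynomial time, and $c(F_0)\le\lp$. Let $M(u):=\{v\ne u:uv\notin F_0\}$. Then
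\begin{equation}\label{eq:deg}
 |M(u)|<q\ \text{ for every }u,\qquad |\{u:v\in M(u)\}|<q\ \text{ for every }v.
\end{equation}
Every $(A,B)\in\cP$ has $B\subseteq M(u)$ for all $u\in A$. In particular $|A|,|B|<q$.

We call $(A,B)\in\cP$ \emph{low} if $|B|\ge q/2$. By \eqref{eq:deg}, two low pairs with intersecting tail sets are dependent. A deficient pair has $|A|+|B|>q$, so it is low whenever $|A|\le q/2$.

\begin{lemma}\label{lem:step}
Given a non-integral vertex $z$ of $P(\cP_U)$, we can find a pair $X_0=(A_0,B_0)\in\cP_U$ that is tight, deficient and low. After Lemma~\ref{lem:tight} is applied to $X_0$, no deficient low pair of $\cP_U$ has a tail set meeting $A_0$.
\end{lemma}
\begin{proof}
A basis $\cL$ of $z$ is cross-free. Suppose no member is low, so that all tail sets have more than $q/2$ nodes. Two members below a common member $Y$ have their tail sets inside $A_Y$, and $|A_Y|<q$. They are therefore dependent, and Lemma~\ref{lem:tu}(b) says that $z$ is integral, a contradiction.

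So some low tight pair has a fractional arc $uv$. The lowest tight pair with $u\in A$ and $v\in B$ is then low as well, and it is deficient because of $uv$. We find it by trying all fractional arcs. Finally, every low pair whose tail set meets $A_0$ is dependent with $X_0$.
\end{proof}

\subsection{Grouping nodes by their neighborhoods}
Lemma~\ref{lem:step} is useful only if $A_0$ is large. To locate the deficient pairs with few tail nodes, define
\[
 \rho(u,w):=q-|M(u)\cap M(w)|,\qquad D(u,r):=\{w\in V:\rho(u,w)<r\}.
\]
We call $D(u,r)$ a \emph{ball}, although $\rho(u,u)>0$.

\begin{lemma}\label{lem:balls}
The following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item $\rho(u,w)\le\rho(u,v)+\rho(v,w)$ for all nodes $u,v,w$.
\item If $(A,B)$ is deficient and $u\in A$, then $A\subseteq D(u,|A|)$.
\item $\sum_{w\in V}(q-\rho(u,w))<q^2$ for every $u$. Hence $|D(u,r)|<q^2/(q-r)$ for $r<q$.
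\end{enumerate}
\end{lemma}
\begin{proof}
For (a), use $|M(u)\cap M(w)|\ge|M(u)\cap M(v)|+|M(v)\cap M(w)|-|M(v)|$ and $|M(v)|<q$. For (b), every $w\in A$ has $\rho(u,w)\le q-|B|<|A|$. The sum in (c) equals $\sum_{v\in M(u)}|\{w:v\in M(w)\}|$, which is less than $q^2$ by \eqref{eq:deg}.
\end{proof}

For a real $s>0$, a set $U$ is \emph{$s$-sparse} if $|D(u,2s)\cap U|\le s$ for all $u\in U$.

\begin{lemma}\label{lem:sparse}
Let $U$ be $s$-sparse, with $s\le q/2$. We can cover all $(A,B)\in\cP_U$ with $|A|\le s$ at cost at most $\lambda(U)$.
\end{lemma}
\begin{proof}
Let $\cF=\{(A,B)\in\cP_U:|A|\le2s\}$. By Lemma~\ref{lem:balls}(b), a deficient pair of $\cF$ has $A\subseteq D(u,2s)\cap U$ for any $u\in A$, and so $|A|\le s$. Only deficient pairs can give violated constraints. We can therefore separate over $P(\cF)$ by checking the subfamilies $\cP_{D(u,2s)\cap U}$ for $u\in U$.

Take two members of a basis whose tail sets intersect. They are deficient, so each has $|A|\le s$ and is low. Hence they are dependent, and their meet and join lie in $\cF$. It follows that the basis is cross-free and satisfies Lemma~\ref{lem:tu}(a). We buy a cheapest vertex.
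\end{proof}

To \emph{peel} a set $U$ at scale $s$ is to repeat the following step while $U$ is not $s$-sparse. Choose a \emph{center} $u\in U$ with $|D(u,2s)\cap U|>s$, and delete the \emph{cluster} $D(u,2s)\cap U$ from $U$. The clusters are disjoint and each has more than $s$ nodes. By Lemma~\ref{lem:balls}(a) and (b),
\begin{equation}\label{eq:peel}
 \text{if $(A,B)$ is deficient, $|A|\le s$, and $A$ meets the cluster of $u$, then }A\subseteq D(u,3s).
\end{equation}

\subsection{Key Lemma}
Lemma~\ref{lem:root} takes care of a ball with at most $q$ nodes. The next lemma handles larger balls.

\begin{lemma}\label{lem:key}
Let $L\subseteq V$ satisfy $\rho(u,w)\le3q/5$ for all $u,w\in L$. We can cover all low pairs of $\cP_L$ at cost at most $18\lambda(L)$.
\end{lemma}
\begin{proof}
Let $h=|L|-q$. If $h\le0$ we use Lemma~\ref{lem:root}, so assume $h>0$ and put $s=h/8$. Lemma~\ref{lem:balls}(c) gives $|L|<5q/2$, so $s<q/2$. We claim that
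\begin{equation}\label{eq:excess}
 |D(u,3s)\cap L|\le q\qquad\text{for every }u\in L.
\end{equation}
Otherwise, count $q$ nodes of this set separately from the other $h$ nodes of $L$. This gives
\[
 \sum_{w\in L}(q-\rho(u,w))\ \ge\ q(q-3s)+h\cdot\frac{2q}{5}\ =\ q^2+qh\Big(\frac25-\frac38\Big)\ >\ q^2,
\]
contradicting Lemma~\ref{lem:balls}(c). We now proceed in two stages.

\paragraph*{Stage (i): tail sets of size at most $s$.}
Peel $L$ at scale $s$, but stop if eight clusters have been deleted. For each center $u$, apply Lemma~\ref{lem:root} to $D(u,3s)\cap L$, as \eqref{eq:excess} allows. Let $U$ be what remains of $L$. If eight clusters were deleted, then $|U|<|L|-8s=q$, and we apply Lemma~\ref{lem:root} to $U$. Otherwise $U$ is $s$-sparse, and we apply Lemma~\ref{lem:sparse}. By \eqref{eq:peel}, every pair of $\cP_L$ with $|A|\le s$ is now covered. We have spent at most $9\lambda(L)$.

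\paragraph*{Stage (ii): the other low pairs.}
Repeat the following at most eight times. Compute a cheapest vertex $z$ of $P(\cP_L)$; its cost is at most $\lambda(L)$. If $z$ is integral, buy it and stop, since all of $\cP_L$ is then covered. If not, find $X_0$ by Lemma~\ref{lem:step} and apply Lemma~\ref{lem:tight}.

Suppose that all eight vertices were non-integral. The eight tail sets $A_0$ are disjoint by Lemma~\ref{lem:step}, and each has more than $s$ nodes by Stage (i). Deleting them from $L$ leaves a set $U'$ with $|U'|<q$. By Lemma~\ref{lem:step} again, every deficient low pair of $\cP_L$ lies in $\cP_{U'}$, and we finish with Lemma~\ref{lem:root}. This stage also costs at most $9\lambda(L)$.
\end{proof}

\subsection{Merging and bounding the cost}
Set $t:=q/30$. Algorithm~\ref{alg:main} puts the pieces together.

\begin{algorithm}[ht]
Compute $F_0$ and set $F\leftarrow F_0$\\
Choose a maximal family of disjoint balls $D(u,3t)$ with more than $q$ nodes each. For each of them, apply Lemma~\ref{lem:key} to $L_u:=D(u,9t)$\label{line:dense}\\
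Peel $V$ at scale $t$. For each center $u$ with $|D(u,3t)|\le q$, apply Lemma~\ref{lem:root} to $D(u,3t)$. Apply Lemma~\ref{lem:sparse} to the set that remains\label{line:peel}\\
Set $a(v)\leftarrow1$ and $b(v)\leftarrow29$ for all $v\in V$\label{line:budget}\\
\While{true}{
 Find a vertex $z$ of $P(\cP)$ minimizing $\Phi(z):=\sum_{uv\notin F}(1+a(u)+b(v))\,c_{uv}z_{uv}$\\
 \If{$z$ is integral}{Buy $z$ and return $F$}
 Find $X_0=(A_0,B_0)$ by Lemma~\ref{lem:step}, and apply Lemma~\ref{lem:tight} to $z$ and $X_0$\\
 Decrease $a$ by one on $A_0$, and decrease $b$ by one on $B_0$
}
\caption{Computing a $k$-connected subgraph}
\label{alg:main}
\end{algorithm}

\begin{lemma}\label{lem:tiny}
Lines~\ref{line:dense} and~\ref{line:peel} cost at most $54\cdot\lp$, and cover every pair of $\cP$ with $|A|\le t$.
\end{lemma}
\begin{proof}
Any two nodes of $L_u$ have $\rho<18t=3q/5$, so Lemma~\ref{lem:key} applies. The sets $L_u$ are disjoint. Indeed, if $w$ were in two of them, then $D(w,12t)$ would contain two disjoint balls with more than $q$ nodes each, whereas $|D(w,12t)|<5q/3$ by Lemma~\ref{lem:balls}(c). So line~\ref{line:dense} costs at most $18\cdot\lp$.

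In line~\ref{line:peel}, if $w\in D(u,3t)$ for a center $u$, then the cluster of $u$ lies in $D(w,5t)$. This ball has fewer than $6q/5=36t$ nodes, so it contains at most $35$ clusters. Each node is thus in at most $35$ of the balls passed to Lemma~\ref{lem:root}. With the remaining set, line~\ref{line:peel} costs at most $36\cdot\lp$.

Now let $(A,B)$ be deficient before line~\ref{line:dense}, with $|A|\le t$. If $A$ meets no cluster, Lemma~\ref{lem:sparse} covers the pair. Otherwise $A\subseteq D(u,3t)$ for a center $u$, by \eqref{eq:peel}. If this ball has at most $q$ nodes, Lemma~\ref{lem:root} covers the pair. If it has more, it meets a ball $D(u',3t)$ chosen in line~\ref{line:dense}, and so lies inside $L_{u'}$. The pair is low, so Lemma~\ref{lem:key} covers it.
\end{proof}

\begin{lemma}\label{lem:loop}
The loop of Algorithm~\ref{alg:main} ends after at most $n+1$ iterations, and costs at most $31\cdot\lp$.
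\end{lemma}
\begin{proof}
By Lemma~\ref{lem:step}, the sets $A_0$ of different iterations are disjoint. This bounds the number of iterations and shows that $a\ge0$ throughout. By Lemma~\ref{lem:tiny}, each $A_0$ has more than $q/30$ nodes. If $v\in B_0$, then $v\in M(u)$ for all $u\in A_0$. So by \eqref{eq:deg}, a node $v$ lies in $B_0$ in at most $29$ iterations, and $b\ge0$ throughout.

Initially the minimum of $\Phi$ is at most $31\cdot\lp$. Consider an iteration with non-integral $z$. Raising $z$ to $1$ on the new arcs of $F$ gives a feasible point for the next iteration. At this point, the update of $a$ and $b$ lowers $\Phi$ by at least the bound in Lemma~\ref{lem:tight}. So the minimum of $\Phi$ drops by at least what we pay. In the last iteration we pay at most $\Phi(z)$, because $1+a(u)+b(v)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The last vertex bought covers all of $\cP$, so $(V,F)$ is $k$-connected. By Lemmas~\ref{lem:tiny} and~\ref{lem:loop}, $c(F)\le(1+54+31)\cdot\lp=86\cdot\lp$.

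If $G$ is undirected, replace each edge by two opposite arcs of the same cost. Copying a fractional solution onto both arcs shows that $\lp$ at most doubles. Run the directed algorithm, and return the edges of which at least one arc was bought. They form a $k$-connected graph of cost at most $172\cdot\lp$.
\end{proof}

\section{Improved bound for Node-Connectivity Augmentation}
We now prove Theorem~\ref{thm:aug}. Here $F_0$ is the given $(k-1)$-connected graph, so $p\le1$ on $\cP$. Put $m:=q+1$. A pair of $\cP$ is \emph{critical} if $p=1$, that is, if $|A|+|B|=m$. Any single arc of $\delta(X)$ covers a critical pair $X$. By \eqref{eq:mod} and \eqref{eq:sub}, the meet and join of dependent critical pairs are critical, and those of dependent deficient pairs are deficient.

A critical pair is \emph{light} if $|A|\le m/2$. Since every critical pair has $|B|<m$,
\begin{equation}\label{eq:light}
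 \text{two light pairs above a common critical pair are dependent.}
\end{equation}
A \emph{core} is a minimal deficient pair. A core lies below every deficient pair that it is dependent with. In particular, distinct cores below a common pair have disjoint tail sets. Each core is the lowest deficient pair with $u\in A$ and $v\in B$ for some $u,v$, so all cores can be listed by minimum cut computations.

The ingredients are Frank's two-phase greedy algorithm~\cite{Fra99} with a size threshold, as in Nutov~\cite{Nut14}, and the covering of ``halo families'' from~\cite{KN05,FL12,Nut14}. Nutov shows that the greedy step leaves $O(n/m)$ small cores in total. Our addition is Lemma~\ref{lem:three}: at most three cores lie below any one light pair.

\paragraph*{The greedy step.}
Start with reduced costs equal to $c$. For $i=1,2,\dots$, let $X_i$ be a minimal critical pair with $|A|\le m/4$ that is not covered by $e_1,\dots,e_{i-1}$, and stop if there is none. Let $e_i\in\delta(X_i)$ have the least reduced cost $y_i$, and subtract $y_i$ from the reduced cost of every arc of $\delta(X_i)$. Then scan the indices in decreasing order, and put $e_i$ into a set $J$ if $J$ does not yet cover $X_i$. We buy $J$. The minimality of $X_i$ gives
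\begin{equation}\label{eq:order}
 \text{if $i\le j$ and $X_i,X_j$ are dependent, then }X_i\preceq X_j.
\end{equation}

\begin{lemma}\label{lem:greedy}
Each $X_i$ is covered by exactly one arc of $J$, and $c(J)\le\lp$. Moreover, $J$ covers every critical pair that lies below some $X_j$.
\end{lemma}
\begin{proof}
By construction $J$ covers $X_i$. Suppose $e_j,e_\ell\in J$ both do, with $j<\ell$. Then $i\le j$, and \eqref{eq:order} and \eqref{eq:light} give $X_i\preceq X_j\preceq X_\ell$. By \eqref{eq:convex}, $e_\ell$ covers $X_j$, so $e_j$ would not have been put into $J$. The arcs of $J$ have reduced cost zero, and all reduced costs are nonnegative. Hence $c(J)=\sum_iy_i\le\sum_iy_i\,x^*(\delta(X_i))\le\lp$.

We prove the last claim by induction on $j$. Suppose it fails for $j$, and let $W\preceq X_j$ be a maximal critical pair not covered by $J$. If $i<j$ and $X_i$ is dependent with $W$, then $X_i\preceq X_j$ by \eqref{eq:light} and \eqref{eq:order}. By induction $J$ covers $W\wedge X_i$, so by \eqref{eq:sub} it does not cover $W\vee X_i$. The maximality of $W$ gives $X_i\preceq W$ for every such $i$.

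Since $W\ne X_j$ and $X_j$ was minimal, some $e_i$ with $i<j$ covers $W$. Then $X_i\preceq W$ and $e_i\notin J$, so some $e_\ell\in J$ with $\ell>i$ covers $X_i$. Thus $X_i\preceq X_\ell$, and $X_\ell$ is dependent with both $W$ and $X_j$ by \eqref{eq:light}. If $\ell\ge j$, then $X_i\preceq W\preceq X_\ell$, and $e_\ell$ covers $W$. If $\ell<j$, then $X_i\preceq X_\ell\preceq W$, and $e_i$ covers $X_\ell$. Both are impossible.
\end{proof}

\begin{lemma}\label{lem:three}
After $J$ is bought, a light deficient pair $Y$ lies above at most three cores.
\end{lemma}
\begin{proof}
Let $\cM$ be the maximal pairs among the $X_i$. By \eqref{eq:order}, no two of them are dependent, and $Q=X_i\in\cM$ is covered by no $e_j$ with $j\ne i$. So $e_i\in J$; we denote this arc by $e_Q$. For a core $C\preceq Y$, let $Z(C)$ be the union of $A_C$ and of the sets $A_Q$ over all $Q\in\cM$ dependent with $C$.

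First we show that $|Z(C)|>m/4$. Suppose not, and join $C$ with these pairs $Q$ one at a time. At each step the two pairs are dependent by \eqref{eq:light}. Their meet is covered by $J$ and $Q$ is covered only once, so their join is deficient by \eqref{eq:sub}. We end with a deficient pair $W$ with tail set $Z(C)$. As the greedy step has stopped, some $e_i$ covers $W$. Take $Q\in\cM$ above $X_i$. Both $Q$ and $W$ are above $X_i\wedge W$, so they are dependent. Then $Q$ is dependent with $C$ or with one of the joined members of $\cM$, and in either case $Q$ was itself joined. So $X_i\preceq Q\preceq W$. By \eqref{eq:convex}, $e_i=e_Q\in J$, although $W$ is deficient.

Next, let $\cM_Y$ be the members of $\cM$ that are dependent with some core below $Y$. Each $Q\in\cM_Y$ is dependent with $Y$ by \eqref{eq:light}. Since $Y\vee Q$ is critical,
\[
 |B_Y\setminus B_Q|=|A_Q\setminus A_Y|<m/4.
\]
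As $|B_Y|\ge m/2$, distinct $Q,Q'\in\cM_Y$ have $B_Y\cap B_Q\cap B_{Q'}\ne\emptyset$. They are not dependent, so $A_Q\cap A_{Q'}=\emptyset$. The pairs $Y\vee Q$ and $Y\vee Q'$ are dependent, and their meet $(A_Y,\,B_Y\cap(B_Q\cup B_{Q'}))$ is critical. This forces $B_Y\subseteq B_Q\cup B_{Q'}$. The sets $B_Y\setminus B_Q$ are therefore pairwise disjoint, and
\begin{equation}\label{eq:pack}
 \Big|A_Y\cup\bigcup_{Q\in\cM_Y}A_Q\Big|=|A_Y|+\sum_{Q\in\cM_Y}|B_Y\setminus B_Q|\le m.
\end{equation}

Finally, suppose $Q\in\cM_Y$ and $A_Q$ meets the tail set of a core $C\preceq Y$. Then $Q$ and $C$ are dependent, since $B_C\supseteq B_Y$. Some arc of $J$ covers $Q\wedge C$, and it does not cover $C$, so it is $e_Q$. Hence $A_C$ contains the tail of $e_Q$, which holds for at most one core below $Y$. The sets $Z(C)$ are thus disjoint. Each has more than $m/4$ nodes, so by \eqref{eq:pack} there are at most three.
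\end{proof}

\begin{lemma}\label{lem:halo}
At cost at most $\lp$, we can cover all deficient pairs that lie above exactly one core.
\end{lemma}
\begin{proof}
Let $\cH$ be this family. Two dependent members have the same core, since their meet is deficient. Any core below their join is dependent with one of them, and so lies below it. Hence their meet and join are in $\cH$. Also, two members below a common member have the same core, so they are dependent. By Lemma~\ref{lem:tu}(b), $P(\cH)$ is integral.

To separate over the members above a core $C$, give infinite capacity in the cut network to the arcs of $F$, and to auxiliary arcs from all of $A_{C'}$ to all of $B_{C'}$ for each other core $C'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aug}]
Run the greedy step, and then apply Lemma~\ref{lem:halo} twice, recomputing the cores in between. This costs at most $3\cdot\lp$. A pair that is still deficient lies above two cores of the second application, and these have disjoint tail sets. Each of them lies above two cores of the first application. By Lemma~\ref{lem:three}, the pair is not light.

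All deficient pairs now have $m/2<|A|<m$, so any two below a common one are dependent. By Lemma~\ref{lem:tu}(b), $P(\cP)$ is integral. Buying a cheapest vertex gives a solution of total cost at most $4\cdot\lp$.

For undirected $G$, replace each edge by two arcs as before and omit this last purchase. The edges bought cost at most $6\cdot\lp$. If the resulting graph had a separator of $k-1$ nodes, with sides $A$ and $B$ and $|A|\le|B|$, then $(A,B)$ would be a light deficient pair. So the graph is $k$-connected.
\end{proof}

\begin{thebibliography}{GHJS23}

\bibitem[ACL13]{ACL13}
Ashkan Aazami, Joseph Cheriyan, and Bundit Laekhanukit.
A bad example for the iterative rounding method for mincost $k$-connected spanning subgraphs.
{\em Discrete Optimization}, 10(1), 2013.

\bibitem[AHS22]{AHS22}
Haris Angelidakis, Dylan Hyatt-Denesik, and Laura Sanit\`a.
Node connectivity augmentation via iterative randomized rounding.
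{\em Mathematical Programming}, 2022. arXiv:2108.02041.

\bibitem[CV14]{CV14}
Joseph Cheriyan and L\'aszl\'o A. V\'egh.
Approximating minimum-cost $k$-node connected subgraphs via independence-free graphs.
{\em SIAM J. Comput.}, 43(4), 2014.

\bibitem[CVV03]{CVV03}
Joseph Cheriyan, Santosh Vempala, and Adrian Vetta.
An approximation algorithm for the minimum-cost $k$-vertex connected subgraph.
{\em SIAM J. Comput.}, 32(4), 2003.

\bibitem[CVV06]{CVV06}
Joseph Cheriyan, Santosh Vempala, and Adrian Vetta.
Network design via iterative rounding of setpair relaxations.
{\em Combinatorica}, 26(3), 2006.

\bibitem[FJ95]{FJ95}
Andr\'as Frank and Tibor Jord\'an.
Minimal edge-coverings of pairs of sets.
{\em J. Combin. Theory Ser. B}, 65(1), 1995.

\bibitem[FL12]{FL12}
Jittat Fakcharoenphol and Bundit Laekhanukit.
An $O(\log^2k)$-approximation algorithm for the $k$-vertex connected spanning subgraph problem.
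{\em SIAM J. Comput.}, 41(5), 2012.

\bibitem[FNR15]{FNR15}
Takuro Fukunaga, Zeev Nutov, and R.~Ravi.
Iterative rounding approximation algorithms for degree-bounded node-connectivity network design.
{\em SIAM J. Comput.}, 44(5), 2015.

\bibitem[Fra99]{Fra99}
Andr\'as Frank.
Increasing the rooted-connectivity of a digraph by one.
{\em Mathematical Programming}, 84(3), 1999.

\bibitem[FT89]{FT89}
Andr\'as Frank and \'Eva Tardos.
An application of submodular flows.
{\em Linear Algebra Appl.}, 114/115, 1989.

\bibitem[GHJS23]{GHJS23}
Waldo G\'alvez, Dylan Hyatt-Denesik, Afrouz Jabal Ameli, and Laura Sanit\`a.
Node connectivity augmentation of highly connected graphs.
arXiv:2311.17010, 2023.

\bibitem[GLS88]{GLS88}
Martin Gr\"otschel, L\'aszl\'o Lov\'asz, and Alexander Schrijver.
{\em Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[HJS22]{HJS22}
Dylan Hyatt-Denesik, Afrouz Jabal Ameli, and Laura Sanit\`a.
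Finding almost tight witness trees.
arXiv:2211.12431, 2022.

\bibitem[KN05]{KN05}
Guy Kortsarz and Zeev Nutov.
Approximating $k$-node connected subgraphs via critical graphs.
{\em SIAM J. Comput.}, 35(1), 2005.

\bibitem[KR96]{KR96}
Samir Khuller and Balaji Raghavachari.
Improved approximation algorithms for uniform connectivity problems.
{\em J. Algorithms}, 21(2), 1996.

\bibitem[KV94]{KV94}
Samir Khuller and Uzi Vishkin.
Biconnectivity approximations and graph carvings.
{\em J. ACM}, 41(2), 1994.

\bibitem[Nut14]{Nut14}
Zeev Nutov.
Approximating minimum-cost edge-covers of crossing biset-families.
{\em Combinatorica}, 34(1), 2014.

\bibitem[Nut20]{Nut20}
Zeev Nutov.
2-node-connectivity network design.
In {\em Proceedings of the 18th Workshop on Approximation and Online Algorithms (WAOA)}, 2020.

\bibitem[Nut22]{Nut22}
Zeev Nutov.
A $4+\epsilon$ approximation for $k$-connected subgraphs.
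{\em J. Comput. Syst. Sci.}, 123, 2022.

\bibitem[RW97]{RW97}
R.~Ravi and David P. Williamson.
An approximation algorithm for minimum-cost vertex-connectivity problems.
{\em Algorithmica}, 18(1), 1997. Erratum in {\em Algorithmica}, 34(1), 2002.

\bibitem[Sch82]{Sch82}
Alexander Schrijver.
Min-max relations for directed graphs.
{\em Annals of Discrete Mathematics}, 16, 1982.

\bibitem[Sch86]{Sch86}
Alexander Schrijver.
{\em Theory of Linear and Integer Programming}. Wiley, 1986.

\end{thebibliography}
\end{document}
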